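\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\E{\mathbb{E}}
\newcommand\Prb{\mathbb{P}}
\newcommand\bE{\mathbf{E}}
\newcommand\bP{\mathbf{P}}
\newcommand\hE{\widehat{\mathbf{E}}}
\newcommand\hP{\widehat{\mathbf{P}}}
\newcommand\cC{\mathcal{C}}
\newcommand\cE{\mathcal{E}}
\newcommand\cG{\mathcal{G}}
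\newcommand\ind{\mathbf{1}}
\DeclareMathOperator\dist{dist}

\title{Percolation in random colourings of $\R^d$\\ with fewer than $d$ colours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $q$-colouring of $\R^d$ is a cover of $\R^d$ by $q$ closed sets, and a random colouring is said to percolate if almost surely one of these sets has an unbounded component. Critical site percolation on the triangular lattice gives a 2-colouring of the plane which does not percolate. It has long been expected that short-range models cannot behave in this way in three or more dimensions, but proofs have been available only for particular models, and have generally relied on positive association.

In this paper we prove that a random colouring of $\R^d$ with at most $d-1$ colours percolates whenever it is a finitary factor of an i.i.d.\ process whose coding radius has finite moments of all orders. No positive association, finite energy or rotational symmetry is assumed. It follows that every continuous random function of this kind on $\R^d$, $d\ge3$, has an unbounded level surface. We also show that every stationary finitely dependent 2-colouring percolates when $d\ge4$.
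\end{abstract}

\section{Introduction}

A \emph{$q$-colouring} of $\R^d$ is a tuple $(F_1,\dots,F_q)$ of closed sets whose union is $\R^d$. A random $q$-colouring is \emph{stationary} if its law is invariant under translations by $\Z^d$, and it \emph{percolates} if almost surely some $F_i$ has an unbounded connected component. The basic example is the pair of excursion sets $\{f\ge0\}$ and $\{f\le0\}$ of a random continuous function $f$. Lattice models also fit into this framework. Let $\T^d$ be the graph on $\Z^d$ in which distinct $u$ and $v$ are adjacent if $u-v$ or $v-u$ lies in $\{0,1\}^d$. This is the graph of the standard triangulation of $\R^d$, and a colouring of its vertices gives a colouring of $\R^d$ by colouring the closed dual cells.

We will be concerned with colourings that are built locally from independent randomness. Let $X=(X_z)_{z\in\Z^d}$ be i.i.d.\ random variables with values in a standard Borel space. A random colouring is a \emph{factor} of $X$ if it is given by a measurable function of $X$ which commutes with translations by $\Z^d$. A \emph{coding radius} for the factor is a function $R$ of $X$, with values in the non-negative integers, such that for each $t$ the variables $X_z$ with $z\in[-t,t]^d$ determine whether $R\le t$ and, when it is, determine the sets $F_i\cap[0,1]^d$. We call a colouring \emph{short-range} if it is a factor with a coding radius all of whose moments are finite. Short-range continuous functions and short-range colourings of $\Z^d$ are defined in the same way, using the restriction to $[0,1]^d$ and the colour of the origin respectively.

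This is a large class. It contains all \emph{block factors} (those for which $R$ is bounded), and in particular moving averages of white noise or of a Poisson process with a smooth compactly supported kernel of arbitrary sign. It also contains independently coloured Poisson--Voronoi tessellations, the Ising model at every temperature above the critical one~\cite{vdBS}, and anything obtained from these by a translation-invariant local rule.

The Hex theorem~\cite{Gale} shows that if there are at most $d$ colours, then there are arbitrarily large monochromatic connected sets. These need not join up into an unbounded one: if the vertices of the triangular lattice $\T^2$ are given two colours independently and uniformly, then all monochromatic clusters are finite~\cite{Kesten}. Similarly, Alexander~\cite{Alexander} showed that the level lines of a wide class of positively correlated planar fields are all bounded. In the physics literature this is regarded as a peculiarity of the plane, and the two phases of a three-dimensional medium are expected to percolate simultaneously at intermediate densities (see, for example, the survey~\cite{Isichenko}). This leads to the following question.

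\begin{question}\label{q:main}
Does every short-range $2$-colouring of\/ $\R^3$ percolate?
\end{question}

We have not found the question stated in this generality, but special cases of it and its close relatives have received a good deal of attention. For independent colours a positive answer follows from the theorem of Campanino and Russo~\cite{CR} that the critical probability for site percolation on $\Z^3$ is less than $1/2$. Jiang and Lang~\cite{JL1} showed that both signs percolate in the high-temperature Ising model on three-dimensional lattices of triangular type (see also~\cite{JL2}), and Drewitz, Pr\'evost and Rodriguez~\cite{DPR} proved the corresponding statement for the Gaussian free field. In the continuum the problem was put forward by Sarnak, who conjectured that the monochromatic random wave has an unbounded nodal hypersurface when $d\ge3$. Duminil-Copin, Rivera, Rodriguez and Vanneuville~\cite{DRRV} proved this property for smooth isotropic Gaussian fields with a non-negative, rapidly decaying kernel, and wrote that they expect it to hold more generally. Rivera~\cite{Rivera} used their work to treat random waves in sufficiently high dimension.

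All of these proofs use special features of the model. In particular, the argument of~\cite{DRRV} needs the FKG inequality, the Russo--Seymour--Welsh theorem, and Gaussian tools which stand in for finite energy. We know of no earlier result which applies to all two-coloured block factors in any one dimension. In this paper we answer Question~\ref{q:main}, and the corresponding question for any number of colours smaller than the dimension.

\begin{theorem}\label{thm:main}
Let $d\ge3$ and $q\le d-1$. Then every short-range $q$-colouring of\/ $\R^d$ percolates. Moreover, the probability that some colour has an unbounded component meeting $[-4d,4d]^d$ is at least a constant $c>0$ which depends only on $d$ and the law of the coding radius.
\end{theorem}

\begin{corollary}\label{cor:lattice}
For $d\ge3$, every short-range colouring of\/ $\Z^d$ with at most $d-1$ colours almost surely has an infinite monochromatic cluster in $\T^d$.
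\end{corollary}

For two colours the bound on the dimension is best possible. With $d+1$ colours the theorem fails in every dimension, as there is a deterministic $\Z^d$-periodic $(d+1)$-colouring with bounded components. Some condition on the coding radius is also needed. Indeed, the nested families of finite sets known as toasts can be constructed as factors with a finite coding radius~\cite{GR,HSW}, and if we colour a neighbourhood of their boundaries black and everything else white, then all clusters are finite.

The uniformity of $c$ in Theorem~\ref{thm:main} allows us to pass to limits, and this gives unbounded level sets even for functions whose law has no sign symmetry.

\begin{theorem}\label{thm:level}
Let $d\ge3$ and let $f\colon\R^d\to\R^k$ be a short-range continuous function.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If\/ $k=1$, then there is a deterministic level $\lambda$ such that almost surely each of $\{f\ge\lambda\}$, $\{f\le\lambda\}$ and $\{f=\lambda\}$ has an unbounded component. If $f$ and $-f$ have the same law, then we may take $\lambda=0$.
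\item If\/ $k\le d-2$, then almost surely $f$ is constant on some unbounded connected set.
\end{enumerate}
\end{theorem}

For instance, the convolution of white noise with any smooth compactly supported kernel has an unbounded nodal component when $d\ge3$, whether or not the kernel is non-negative or radial. Note, however, that Theorem~\ref{thm:level} does not contain the results of~\cite{DRRV}. They obtain an interval of levels and percolation in a slab, and they allow kernels of unbounded support. Our results also say nothing about Sarnak's conjecture itself.

A second natural notion of locality is \emph{finite dependence}: there is a $k$ such that the restrictions of the colouring to any two unions of unit lattice cubes at distance greater than $k$ are independent. Block factors are finitely dependent, but the converse is false~\cite{BGM}. For this class we have the following result, which needs one more dimension.

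\begin{theorem}\label{thm:findep}
For $d\ge4$, every stationary finitely dependent $2$-colouring of\/ $\R^d$ percolates.
\end{theorem}

The proofs of Theorems~\ref{thm:main} and~\ref{thm:findep} never glue two paths together, which is why they need neither positive association nor finite energy. By the Hex theorem, a typical point on a surface of dimension $q$ lies in a large monochromatic cluster of that surface with a probability which is small, but only polynomially so. The spare dimension provides a great many surfaces through the point, and a second moment argument shows that with probability bounded away from zero one of them succeeds. Second moment arguments over random families of paths are well known in percolation, see for example~\cite{BPP,CD}, and the independence of parallel planes is used in~\cite{DRRV}.

In $\R^4$ there is a large family of planes which pairwise meet in a single point, and this makes the proof of Theorem~\ref{thm:findep} short. In the setting of Theorem~\ref{thm:main} two typical hypersurfaces meet in an unbounded set, and we control the resulting correlations using the Efron--Stein decomposition. We use the fact that a well spread random set rarely contains a given set of coordinates, much as in the work of Galicza and Pete~\cite{GP} on sparse reconstruction, together with a level inequality of the kind introduced by Keevash, Lifshitz, Long and Minzer~\cite{KLLM}.

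We collect some notation and preliminary results below. In Section~\ref{sec:short} we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:lattice}, and in Section~\ref{sec:level} we deduce Theorem~\ref{thm:level}. Section~\ref{sec:findep}, which depends only on the preliminaries, contains the proof of Theorem~\ref{thm:findep}. We finish with some open problems in Section~\ref{sec:open}.

\subsection{Notation and preliminaries}

Distances and diameters are measured in the supremum norm $|\cdot|$. For $u\in\Z^n$ we write $B_r(u)=\{w\in\Z^n:|w-u|\le r\}$, $B_r=B_r(0)$ and $Q_u=u+[0,1]^n$. For $D\subseteq\Z^n$ we write $Q_D=\bigcup_{u\in D}Q_u$ and $\partial D=\{w\in\Z^n:\dist(w,D)=1\}$. The symbols $\Prb$, $\E$ and $\|\cdot\|_s$ refer to the randomness of the colouring. Factors of i.i.d.\ processes and stationary finitely dependent colourings are ergodic, so translation-invariant events have probability 0 or 1.

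A \emph{continuum} is a non-empty compact connected set. We will use the \emph{boundary bumping theorem}, which says that if $U$ is a non-empty proper open subset of a continuum $K$, then the closure of each component of $U$ meets $K\setminus U$ (see Chapter~V of~\cite{Nadler}).

\begin{lemma}\label{lem:limit}
Let $K_1,K_2,\dots$ be continua in $\R^d$ which meet a fixed compact set $Q$ and whose diameters tend to infinity. Then there is an unbounded connected set meeting $Q$, every point of which is a limit of points $x_j\in K_j$ along one fixed subsequence.
\end{lemma}
\begin{proof}
Choose $y_j\in K_j\cap Q$. Pass to a subsequence along which $y_j\to y$ and, for every large integer $\rho$, the component of $y_j$ in $K_j\cap[-\rho,\rho]^d$ converges in the Hausdorff metric. By boundary bumping these components reach the boundary of $[-\rho,\rho]^d$ for large $j$. So each limit is a continuum joining $y$ to that boundary, and we take the union of the limits.
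\end{proof}

It follows from Lemma~\ref{lem:limit} and boundary bumping that a closed set has an unbounded component meeting $Q$ if and only if it contains arbitrarily large continua meeting $Q$. The existence of a continuum joining two given compact sets within a bounded region is a closed condition, so the connection events below are measurable.

We will look at colourings along graphs of functions. Let $(F_1,\dots,F_n)$ be an $n$-colouring of $\R^d$, where $n<d$, and let $\psi\colon\R^n\to\R^{d-n}$ be continuous. Then the sets $A_i=\{x\in\R^n:(x,\psi(x))\in F_i\}$ form a colouring of $\R^n$. We call $(A_i\cap Q_u)_{i\le n}$ the \emph{patch} at $u$. For $v\in U\subseteq\Z^n$, let $\cC_v^U$ be the set of $w\in U$ such that, for some $i$, a continuum in $A_i\cap Q_U$ meets both $Q_v$ and $Q_w$. Given a positive integer $N$, put
\[
 Y_v^U=\min\{|\cC_v^U|,N\}.
\]
We omit the superscript when $U=\Z^n$. Observe that $1\le Y_v^U\le Y_v\le N$, and that $Y_v^U$ depends only on the patches at points of $U$.

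The next lemma is a last-exit decomposition, in the spirit of Hammersley~\cite{Hammersley}.

\begin{lemma}\label{lem:exit}
If $v\in D\subseteq\Z^n$, then $Y_v\le\min\{|D|,N\}+\sum_{w\in\partial D}Y_w^{D^c}$.
\end{lemma}
\begin{proof}
It is enough to show that each $z\in\cC_v\setminus D$ lies in $\cC_w^{D^c}$ for some $w\in\partial D$. Let $K\subseteq A_i$ be a continuum meeting $Q_v$ and containing a point $x\in Q_z$. If $x\in Q_D$, then $z\in\partial D$ and we take $w=z$. Otherwise let $K'$ be the closure of the component of $x$ in $K\setminus Q_D$. Then $K'\subseteq A_i\cap Q_{D^c}$, and $K'$ meets $Q_D$ by boundary bumping. A point of $K'\cap Q_D$ lies in $Q_w$ for some $w\in\partial D$, and $z\in\cC_w^{D^c}$.
\end{proof}

Our only use of the bound on the number of colours is through the following lemma.

\begin{lemma}\label{lem:hex}
For each integer $t\ge1$, at least $t$ of the points $u\in\{0,\dots,t-1\}^n$ satisfy $|\cC_u|\ge t$.
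\end{lemma}
\begin{proof}
The Hex theorem~\cite{Gale} states that every $n$-colouring of a box in $\T^n$ has a monochromatic path joining two opposite faces. Apply this to finer and finer grids in $[0,t]^n$, giving each grid point a colour $i$ for which it lies in $A_i$. A subsequential Hausdorff limit of the paths is a continuum in some $A_i$ joining opposite faces of $[0,t]^n$. It meets $Q_u$ for at least $t$ points $u\in\{0,\dots,t-1\}^n$, and each of these has $|\cC_u|\ge t$.
\end{proof}

Finally we recall the Efron--Stein decomposition (see Section~8.3 of~\cite{ODonnell}). Let $(Z_i)$ be a countable family of independent random variables, and write $Z_V=(Z_i)_{i\in V}$. Every square-integrable function $h$ of the family is an orthogonal sum $h=\sum_Sh^S$ over finite sets of indices, where $h^S$ is linear in $h$ and
\begin{equation}\label{eq:ES}
 \E[h\mid Z_V]=\sum_{S\subseteq V}h^S\qquad\text{for every set }V.
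\end{equation}
We write $h^{=m}=\sum_{|S|=m}h^S$. If the variables are grouped into blocks and each block is regarded as a single variable, then $h^{=m}$ becomes the sum of the $h^S$ for which $S$ meets exactly $m$ blocks.

The following lemma is a weak form of the level inequalities for global functions in~\cite{KLLM,KLM}. For completeness we prove it in Section~\ref{sec:levelproof}.

\begin{lemma}\label{lem:global}
Let $m\ge0$, let $s\ge4$ be even, and let $0<\gamma\le H$. Let $h$ be a function of finitely many independent variables $Z_i$ such that, almost surely, $0\le h\le H$ and $\E[h\mid Z_T]\le\gamma$ whenever $|T|\le m$. Then
\[
 \|h^{=m}\|_2\le C_{m,s}\,\gamma\,(H/\gamma)^{1/s},
\]
where $C_{m,s}$ depends only on $m$ and $s$.
\end{lemma}

\section{Short-range colourings}\label{sec:short}

Throughout this section we fix a short-range colouring of $\R^d$ with coding radius $R$, and set $n=d-1\ge2$. By adding empty colours we may assume that there are exactly $n$ colours. We write $C$ for constants, which may change from line to line and depend only on $d$ and the law of $R$. In particular they do not depend on $N$ or $\psi$.

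Call $\psi\colon\R^n\to\R$ a \emph{surface} if it is $3n$-Lipschitz and $\psi(0)\in[0,1]$. Given $N$ and a surface $\psi$, define
\[
 \chi(v)=\|Y_v\|_n\in[1,N]\qquad\text{and}\qquad h=\big(Y_0/\chi(0)\big)^n.
\]
Thus $\chi(v)$ is a function of $\psi$ alone, while $h$ is a function of $\psi$ and $X$ with $\E h=1$. The main work goes into the following proposition.

\begin{proposition}\label{prop:moment}
For every $N$ there is a probability measure $\hP$ on surfaces, with expectation $\hE$, such that $\hE[\chi(0)^{-n}]\le1/N$ and the random variable $M=\hE h$ satisfies $\|M\|_2\le C$.
\end{proposition}

We first derive Theorem~\ref{thm:main} from the proposition, which we then prove in Section~\ref{sec:propproof}.

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For an integer $K$, let $G_K$ be the event that some $F_i$ contains a continuum of diameter at least $K$ which meets $[-4d,4d]^d$. For every surface, the part of the graph lying over $Q_0$ is contained in this box. So if $G_K$ fails, then $\cC_0\subseteq B_{K+1}$ for every surface, and hence $M\le(2K+3)^{n^2}/N$. Since $\E M=1$, the Cauchy--Schwarz inequality gives
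\[
 1\le\frac{(2K+3)^{n^2}}{N}+C\,\Prb(G_K)^{1/2}.
\]
Letting $N\to\infty$, we see that $\Prb(G_K)\ge C^{-2}$ for all $K$. The events $G_K$ are decreasing, and on their intersection some $F_i$ has an unbounded component meeting the box, by Lemma~\ref{lem:limit}. This proves the second statement, and the first follows by ergodicity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lattice}]
The dual cell of $v\in\Z^d$ is the set of points whose barycentric coordinate at $v$, in the standard triangulation, is at least as large as any other. Let $F_i$ be the union of the dual cells of the vertices of colour $i$. This is a short-range colouring of $\R^d$. The cells are compact and locally finite, and two of them meet only if their vertices are adjacent in $\T^d$. An unbounded component of $F_i$ therefore gives an infinite cluster of colour $i$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:moment}}\label{sec:propproof}

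The proof has two halves. We first work with a fixed surface, and show that conditioning on a few variables cannot make $h$ much larger and that $h$ essentially depends only on variables close to the surface. We then construct a random surface which is unlikely to pass close to any given large set. The proposition will follow by combining these facts one scale at a time.

Fix a surface $\psi$. For $z\in\Z^d$ let $R_z$ be the translate of $R$ to $z$, and for $u\in\Z^n$ let $\varrho_u$ be the maximum of $R_{(u,y)}$ over the integers $y$ with $|y-\psi(u)|\le3n+1$. The corresponding unit cubes cover the graph of $\psi$ over $Q_u$. By a union bound, $\Prb(\varrho_u\ge t)$ decays faster than any power of $t$, uniformly in $u$ and $\psi$. As $\psi$ is $3n$-Lipschitz, we also have the following property.
\begin{enumerate}[label=(\Alph*),start=23]
\item\label{W} For each integer $t\ge1$, the event $\{\varrho_u<t\}$, and the patch at $u$ on this event, are determined by the variables $X_{(w,y)}$ with $|w-u|<t$ and $|y-\psi(w)|\le(3n+1)t$.
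\end{enumerate}
For $T\subseteq\Z^n$ we abbreviate $X_{T\times\Z}$ to $X_{[T]}$.

The values $\chi(v)$ may vary a great deal along the surface, so we compare them with a regularised maximum. Let $\eta=1/(20n)$ and
\[
 \chi^*(u)=\sup_{w\in\Z^n}\frac{\chi(w)}{(1+|w-u|)^\eta},\qquad
 \Gamma=\Big(\frac{\chi^*(0)}{\chi(0)}\Big)^n.
\]
Note that $\chi(w)\le\chi^*(w)\le(1+|w-u|)^\eta\chi^*(u)$ for all $u$ and $w$.

\begin{lemma}\label{lem:condition}
Let $r\ge1$ and $0\in T\subseteq B_r$. Then almost surely
\[
 \E[h\mid X_{[T]}]\le C\,\Gamma\,|T|^n\,r^{1/20}.
\]
In particular, $\E[h\mid X_{[B_r]}]\le C\,\Gamma\,r^{n^2+1}$.
\end{lemma}
\begin{proof}
Let $K$ be the supremum of
\begin{equation}\label{eq:ratio}
 (1+t)^{n+2}\,\big\|Y_v\ind_{\{\varrho_u\ge t\}}\big\|_n\big/\chi^*(u)
\end{equation}
over all integers $t\ge0$ and all $u,v\in\Z^n$ with $|u-v|\le1$. This is finite, because $Y_v\le N$ and $\chi^*\ge1$.

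\begin{claim}\label{claim:K}
If $T\subseteq\Z^n$ is finite and $v\in T$, then $\E[Y_v^n\mid X_{[T]}]^{1/n}\le CK\sum_{w\in T}\chi^*(w)$.
\end{claim}
\begin{proof}
Let $D=\{u:\varrho_u\ge\dist(u,T)\}$, which contains $T$, and put
\[
 Z=|D|+\sum_{w\in\partial D}Y_w^{D^c}.
\]
By~\ref{W}, the set $D$ and the patches outside it are determined by $X_{[T^c]}$, so $Z$ is independent of $X_{[T]}$. Lemma~\ref{lem:exit} gives $Y_v\le Z$, and hence $\E[Y_v^n\mid X_{[T]}]^{1/n}\le\|Z\|_n$. On the other hand,
\[
 Z\le\sum_{u\in\Z^n}\sum_{w\in B_1(u)}Y_w\ind_{\{\varrho_u\ge\dist(u,T)\}},
\]
so by Minkowski's inequality and the definition of $K$,
\[
 \|Z\|_n\le3^nK\sum_u\frac{\chi^*(u)}{(1+\dist(u,T))^{n+2}}
 \le3^nK\sum_{w\in T}\chi^*(w)\sum_u(1+|u-w|)^{\eta-n-2}.
\]
The last sum converges, which proves the claim.
\end{proof}

We now use the claim to bound $K$ itself. For $t\ge1$ the event $\{\varrho_u\ge t\}$ is determined by $X_{[T]}$ with $T=B_t(u)$. So~\eqref{eq:ratio} is at most
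\[
 CK(1+t)^{2n+3}\,\Prb(\varrho_u\ge t)^{1/n},
\]
and this is at most $K/2$ once $t\ge t_0$, where $t_0$ depends only on $d$ and the law of $R$. For $t<t_0$, the quantity~\eqref{eq:ratio} is at most $2(1+t_0)^{n+2}$. As $K$ is finite, it follows that $K\le2(1+t_0)^{n+2}$. The lemma now follows from Claim~\ref{claim:K} with $v=0$, since $\chi^*(w)\le(2r)^\eta\chi^*(0)$ for $w\in B_r$.
\end{proof}

Next we fix the scales. Let $\kappa=80n^2$, and for $j\ge0$ put
\[
 t_j=2^j,\qquad L_j=t_j^4,\qquad r_j=t_j^\kappa,
\]
so that $L_j^{n^2}=r_j^{1/20}$. Define
\[
 \Lambda_j=B_{r_j}\times\Z,\qquad
 V_j=\{(u,y)\in\Lambda_j:|y-\psi(u)|\le(3n+1)t_j\}.
\]
Thus $V_j$ is a thin neighbourhood of the surface in $\Lambda_j$. Partition $\Z^n$ into the cubes $L_jz+\{0,\dots,L_j-1\}^n$ with $z\in\Z^n$. A \emph{$j$-block} is a non-empty set of the form $(P\times\Z)\cap\Lambda_j$, where $P$ is one of these cubes.

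\begin{lemma}\label{lem:local}
For all $j\ge0$, we have $\big\|\E[h\mid X_{\Lambda_j}]-\E[h\mid X_{V_j}]\big\|_2\le C\,\Gamma/r_j$.
\end{lemma}
\begin{proof}
We drop the subscript $j$. For $u\in\Z^n$ let $\tau_u=\max\{t,|u|-r\}$, and let $\cE$ be the event that $\varrho_u<\tau_u$ for all $u$. By~\ref{W}, the event $\cE$ and all the patches on this event are determined by the variables outside $\Lambda\setminus V$. So $\E[h\ind_\cE\mid X_\Lambda]$ is a function of $X_V$. Since conditional expectation is an orthogonal projection, the square of the norm in the statement is at most
\[
 \big\|\E[h\ind_{\cE^c}\mid X_\Lambda]\big\|_2^2\le C\,\Gamma\,r^{n^2+1}\,\E[h\ind_{\cE^c}],
\]
where we have used Lemma~\ref{lem:condition}.

Both $|u|+\tau_u$ and $|u|+r$ are at most $3\tau_u^\kappa$. The event $\{\varrho_u\ge\tau_u\}$ is determined by $X_{[T]}$ with $T=B_{|u|+\tau_u}$, so by Lemma~\ref{lem:condition} and the decay of the tail of $\varrho_u$,
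\[
 \E\big[h\ind_{\{\varrho_u\ge\tau_u\}}\big]
 \le C\,\Gamma\,\tau_u^{\kappa(n^2+1)}\,\Prb(\varrho_u\ge\tau_u)
 \le C\,\Gamma\,(|u|+r)^{-n^2-n-3}.
\]
Summing over $u$ gives $\E[h\ind_{\cE^c}]\le C\,\Gamma\,r^{-n^2-3}$, as required.
\end{proof}

We now turn to the random surface. It will be a hyperplane of random slope, perturbed at every scale. Take the following independent random variables: $a$ uniform on $[0,1]^n$; $b$ uniform on $[0,1)$; and, for each $\nu\ge0$, an offset $o_\nu$ uniform on $\{0,\dots,4^\nu-1\}^n$ and variables $(\xi_{\nu,z})_{z\in\Z^n}$ uniform on $[0,1]$. With $\phi(x)=\prod_{i=1}^n\max\{1-|x_i|,0\}$, let
\[
 g_\nu(x)=\sum_{z\in\Z^n}\xi_{\nu,z}\,\phi\big(4^{-\nu}(x-o_\nu)-z\big),\qquad
 \psi(x)=\langle a,x\rangle+b+\sum_{\nu\ge0}2^\nu\big(g_\nu(x)-g_\nu(0)\big).
\]
The function $g_\nu$ is a multilinear interpolation of values in $[0,1]$, so $|g_\nu(x)-g_\nu(x')|\le\min\{1,n4^{-\nu}|x-x'|\}$. It follows that $\psi$ is a surface and that
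\begin{equation}\label{eq:flat}
 |\psi(x)-\langle a,x\rangle|\le C(1+|x|^{1/2}).
\end{equation}
We write $\bP$ and $\bE$ for probability and expectation over these variables, and $\bE_a$ for expectation conditional on $a$.

Each $g_\nu$ is stationary under $\Z^n$, and for $w\in\Z^n$ the fractional part of $\psi(w)$ is uniform and independent of $a$ and the $g_\nu$. So, given $a$, the function $x\mapsto\psi(x+w)-\lfloor\psi(w)\rfloor$ has the same law as $\psi$. As the colouring is stationary, we conclude that
\begin{equation}\label{eq:stat}
 \text{given $a$, the law of $\chi(w)$ does not depend on $w$.}
\end{equation}

The measure in Proposition~\ref{prop:moment} is obtained by biasing $\bP$ heavily towards surfaces for which the origin is a good starting point. Let $p=21n^2$, and define $\hP$ by
\[
 \frac{d\hP}{d\bP}=\frac{\chi(0)^p}{\bE_a[\chi(0)^p]}.
\]
The normalisation is chosen so that $a$ is still uniform under $\hP$.

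\begin{lemma}\label{lem:tilt}
We have $\hE[\chi(0)^{-n}]\le1/N$ and $\hE[\Gamma^2]\le C$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:hex}, the sum of $Y_u^n$ over $u\in\{0,\dots,N-1\}^n$ is always at least $N^{n+1}$. Taking expectations and using~\eqref{eq:stat} gives $\bE_a[\chi(0)^n]\ge N$. By H\"older's inequality, $\bE_a[\chi(0)^{p-n}]\,\bE_a[\chi(0)^n]\le\bE_a[\chi(0)^p]$, and the first bound follows.

For the second, note that $\Gamma^2\le(\chi^*(0)/\chi(0))^p$. Using~\eqref{eq:stat} again,
\[
 \hE[\Gamma^2]\le\bE\bigg[\frac{\bE_a[\chi^*(0)^p]}{\bE_a[\chi(0)^p]}\bigg]\le\sum_{w\in\Z^n}(1+|w|)^{-\eta p},
\]
which is finite as $\eta p>n$.
\end{proof}

The next lemma shows that the biased surface remains well spread. The first part comes from the slope and the second from the perturbations.

\begin{lemma}\label{lem:spread}
There is an integer $m$, depending only on $d$, such that the following hold for all $j\ge1$ and all finite $S\subseteq\Lambda_j$.
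\begin{enumerate}[label=\textup{(\roman*)}]
\item If $S\not\subseteq\Lambda_{j-1}$, then $\hP(S\subseteq V_j)\le Cr_j^{-1/2}$.
\item If $S$ meets more than $m$ of the $j$-blocks, then $\hP(S\subseteq V_j)\le Cr_j^{-2n^2-3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), choose $(u,y)\in S$ with $|u|>r_{j-1}=2^{-\kappa}r_j$. If $S\subseteq V_j$, then $|y-\langle a,u\rangle|\le Cr_j^{1/2}$ by~\eqref{eq:flat}. Under $\hP$ the variable $\langle a,u\rangle$ has density at most $1/|u|$, and the bound follows.

For (ii), we drop the subscript $j$. Let $J=4np+\kappa(2n^2+3)$ and $m=7^nJ$. A set of the form $B_{3L}(u)\times\Z$ meets at most $7^n$ blocks, so we can greedily choose $(u_1,y_1),\dots,(u_J,y_J)\in S$ such that $0,u_1,\dots,u_J$ are at distance greater than $3L$ from one another.

Consider the term of $\psi$ with $\nu=2j$, for which $4^\nu=L$ and $2^\nu=t^2$. Given $o_\nu$, choose $z_i\in\Z^n$ with $|(u_i-o_\nu)/L-z_i|\le1/2$. The function multiplying $\xi_{\nu,z_i}$ in $g_\nu$ is at least $2^{-n}$ at $u_i$ and vanishes at distance at least $3L/2$ from $u_i$. In particular, it vanishes at $0$ and at the other chosen points. Let $\cG$ be the $\sigma$-algebra generated by all the variables defining $\psi$ except $\xi_{\nu,z_1},\dots,\xi_{\nu,z_J}$. Given $\cG$, the heights $\psi(u_i)$ are independent and uniform on intervals of length at least $2^{-n}t^2$. Hence
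\begin{equation}\label{eq:unbiased}
 \bP(S\subseteq V\mid\cG)\le Ct^{-J}.
\end{equation}

It remains to allow for the bias. Let $\psi'$ be obtained from $\psi$ by resampling these $J$ variables, and define $Y'$ and $\chi'$ using $\psi'$. The two surfaces have the same patches outside the set $D=\{0\}\cup\bigcup_iB_{3L}(u_i)$. So Lemma~\ref{lem:exit} gives $Y_0\le\sum_{w\in D\cup\partial D}Y'_w$, and therefore
\[
 \chi(0)\le\sum_{w\in D\cup\partial D}\chi'(w).
\]
The set $D\cup\partial D$ is deterministic and has size at most $CL^n$. Given $\cG$, the surfaces $\psi$ and $\psi'$ are independent and identically distributed. By~\eqref{eq:unbiased} and~\eqref{eq:stat}, it follows that
\[
 \bE_a\big[\chi(0)^p\ind_{\{S\subseteq V\}}\big]
 \le Ct^{-J}\,\bE_a\bigg[\Big(\sum_{w\in D\cup\partial D}\chi'(w)\Big)^p\bigg]
 \le Ct^{-J}L^{np}\,\bE_a[\chi(0)^p].
\]
Since $t^{-J}L^{np}=r^{-2n^2-3}$, this proves (ii).
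\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Proposition~\ref{prop:moment}]
The first assertion is part of Lemma~\ref{lem:tilt}, so we need only bound $\|M\|_2$. Let $M_j=\E[M\mid X_{\Lambda_j}]$. This is a bounded martingale converging to $M$, and $M_0\le C\,\hE\Gamma\le C$ by Lemmas~\ref{lem:condition} and~\ref{lem:tilt}. It is therefore enough to show that $\|M_j-M_{j-1}\|_2\le Cr_j^{-1/10}$ for all $j\ge1$.

Fix $j\ge1$, write $r=r_j$, and let $\widetilde M=\hE\big[\E[h\mid X_{V_j}]\big]$. By Lemmas~\ref{lem:local} and~\ref{lem:tilt} we have $\|M_j-\widetilde M\|_2\le C/r$, and so
\begin{equation}\label{eq:step}
 \|M_j-M_{j-1}\|_2\le\big\|\widetilde M-\E[\widetilde M\mid X_{\Lambda_{j-1}}]\big\|_2+C/r.
\end{equation}
Take the Efron--Stein decomposition with respect to $(X_z)_{z\in\Z^d}$. By~\eqref{eq:ES} we have $\widetilde M^S=\hE[\ind_{\{S\subseteq V_j\}}h^S]$, and the Cauchy--Schwarz inequality gives
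\begin{equation}\label{eq:sum}
 \big\|\widetilde M-\E[\widetilde M\mid X_{\Lambda_{j-1}}]\big\|_2^2
 \le\sum_{S\subseteq\Lambda_j,\ S\not\subseteq\Lambda_{j-1}}\hP(S\subseteq V_j)\;\hE\|h^S\|_2^2.
\end{equation}
Let $m$ be as in Lemma~\ref{lem:spread}, and call a finite set $S\subseteq\Lambda_j$ \emph{small} if it meets at most $m$ of the $j$-blocks, and \emph{large} otherwise.

For a fixed surface, regard $h_j=\E[h\mid X_{\Lambda_j}]$ as a function of finitely many independent variables, one for each $j$-block. By Lemma~\ref{lem:condition} it is bounded by $H=C\,\Gamma\,r^{n^2+1}$. Thus the sum of $\|h^S\|_2^2$ over all large sets is at most $H^2$. By Lemmas~\ref{lem:spread}(ii) and~\ref{lem:tilt}, the large sets contribute at most $C/r$ to~\eqref{eq:sum}.

For the small sets we apply Lemma~\ref{lem:condition} with $T$ consisting of the origin and the projections of at most $m$ blocks, so that $|T|\le mL_j^n+1$. This shows that the conditional expectation of $h_j$ given at most $m$ blocks is bounded by $\gamma=C\,\Gamma\,r^{1/10}$. We may use the same constant in $\gamma$ and $H$. Applying Lemma~\ref{lem:global} with $s=20(n^2+1)$ to each of the levels $0,\dots,m$, we obtain
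\[
 \sum_{S\text{ small}}\|h^S\|_2^2\le C\gamma^2(H/\gamma)^{2/s}\le C\,\Gamma^2\,r^{3/10}.
\]
By Lemmas~\ref{lem:spread}(i) and~\ref{lem:tilt}, the small sets contribute at most $Cr^{-1/2}r^{3/10}=Cr^{-1/5}$ to~\eqref{eq:sum}. Together with~\eqref{eq:step}, this gives $\|M_j-M_{j-1}\|_2\le Cr^{-1/10}$, as required.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:global}}\label{sec:levelproof}

We follow the approach of~\cite{KLLM,KLM}, which is to prove a hypercontractive inequality with error terms and then use duality. In this subsection constants depend only on $m$ and $s$.

\begin{proof}[Proof of Lemma~\ref{lem:global}]
Let the variables be $Z_1,\dots,Z_k$. Write $\E_i$ for the operator which averages over $Z_i$, and let $\Delta_i=I-\E_i$ and $\Delta_S=\prod_{i\in S}\Delta_i$. Then $\Delta_Sg=\sum_{U\supseteq S}g^U$. For $\rho\in(0,1)$ let $T_\rho=\prod_i(\E_i+\rho\Delta_i)$, which multiplies $g^U$ by $\rho^{|U|}$.

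\begin{claim}\label{claim:hyper}
There exists $\rho\in(0,1)$, depending only on $s$, such that every bounded function $g$ of $Z_1,\dots,Z_k$ with values in a separable real Hilbert space satisfies
\[
 \E\|T_\rho g\|^s\le\sum_{S\subseteq\{1,\dots,k\}}\E\Big[\E\big[\|\Delta_Sg\|^2\bigm|Z_S\big]^{s/2}\Big].
\]
\end{claim}
\begin{proof}
Suppose first that $k=1$, and write $g=x+W$ where $x=\E g$. Expanding $(\|x\|^2+2\langle x,y\rangle+\|y\|^2)^{s/2}$ shows that
\[
 \|x+y\|^s\le\|x\|^s+s\|x\|^{s-2}\langle x,y\rangle+C_s\big(\|x\|^{s-2}\|y\|^2+\|y\|^s\big).
\]
Choose $\rho$ with $C_s\rho^2\le1$, set $y=\rho W$ and take expectations. This gives
\[
 \E\|T_\rho g\|^s\le\|x\|^s+\|x\|^{s-2}\,\E\|W\|^2+\E\|W\|^s\le\big(\E\|g\|^2\big)^{s/2}+\E\|W\|^s,
\]
as required.

For $k>1$, let $T'$ be the corresponding operator on the first $k-1$ variables. Applying the case $k=1$ in the last variable,
\[
 \E\|T_\rho g\|^s\le\E\Big[\big(\E_k\|T'g\|^2\big)^{s/2}\Big]+\E\|T'\Delta_kg\|^s.
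\]
To bound the first term, regard $g$ as a function of $Z_1,\dots,Z_{k-1}$ with values in the Hilbert space of square-integrable functions of $Z_k$. The induction hypothesis then gives the terms of the sum with $k\notin S$. To bound the second, apply the induction hypothesis to $\Delta_kg$ for each fixed value of $Z_k$. This gives the terms with $k\in S$.
\end{proof}

We now prove the lemma by induction on $m$, the case $m=0$ being trivial. Let $\beta=\gamma(H/\gamma)^{1/s}$ and $g=h^{=m}$. We may assume that $\|g\|_2\ge\beta$.

Let $1\le|S|\le m$ and fix the value of $Z_S$. As a function of the remaining variables, $\Delta_Sg$ is the level $m-|S|$ part of $\Delta_Sh$. The latter is a signed sum of the $2^{|S|}$ functions $(\prod_{i\in U}\E_i)h$ with $U\subseteq S$. For almost every value of $Z_S$, each of these satisfies the hypotheses of the lemma with $m-|S|$ in place of $m$. By induction,
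\[
 \E\big[(\Delta_Sg)^2\bigm|Z_S\big]\le C\beta^2\le C\|g\|_2^2.
\]
The same final bound holds trivially when $S=\emptyset$ or $|S|>m$. Since $T_\rho g=\rho^mg$ and $\sum_S\|\Delta_Sg\|_2^2=2^m\|g\|_2^2$, Claim~\ref{claim:hyper} gives $\|g\|_s\le C\|g\|_2$.

Finally, $0\le h\le H$ and $\E h\le\gamma$ imply that $\|h\|_{s/(s-1)}\le\beta$. By H\"older's inequality,
\[
 \|g\|_2^2=\E[hg]\le\beta\|g\|_s\le C\beta\|g\|_2,
\]
so $\|g\|_2\le C\beta$.
\end{proof}

\section{Level sets}\label{sec:level}

In this section we deduce Theorem~\ref{thm:level} from Theorem~\ref{thm:main}. We need one more topological lemma, whose proof uses two standard facts. The first is the \emph{cut wire theorem}: if no continuum in a compact metric space joins two given closed sets, then the space is a disjoint union of two closed sets, one containing each of them (Chapter~V of~\cite{Nadler}). The second is the \emph{Phragm\'en--Brouwer property}: if $d\ge2$ and a compact set separates two points of $\R^d$, then so does one of its components (Chapter~II of~\cite{Wilder}).

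\begin{lemma}\label{lem:interface}
Let $d\ge2$ and let $(F_1,F_2)$ be a $2$-colouring of\/ $\R^d$ in which both colours have an unbounded component. Then $F_1\cap F_2$ has an unbounded component.
\end{lemma}
\begin{proof}
Suppose not, write $F=F_1\cap F_2$, and let $Q$ be a closed cube meeting an unbounded component of each colour. By Lemma~\ref{lem:limit} there is a closed cube $Q'$, containing $Q$ in its interior, such that no continuum in $F$ joins $Q$ to the boundary of $Q'$. By the cut wire theorem, $F\cap Q'$ is a disjoint union of compact sets $E_1$ and $E_2$, where $E_1$ misses the boundary of $Q'$ and $E_2$ misses $Q$.

The boundary of a sufficiently small neighbourhood of $Q\cup E_1$ lies in the interior of $Q'$, misses $F$, and separates $Q$ from the complement of $Q'$. By the Phragm\'en--Brouwer property, so does one of its components. This component is connected and misses $F_1\cap F_2$, so it is disjoint from one of the two colours. That colour then has no unbounded component meeting $Q$, a contradiction.
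\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:level}]
Let $Q=[-4d,4d]^d$. A coding radius for $f$ is also a coding radius for the preimage under $f$ of any colouring of $\R^k$. So Theorem~\ref{thm:main} applies, with a single constant $c$, to all such preimages with at most $d-1$ colours.

For (i), let $I_+$ be the set of $\lambda\in\R$ such that, with probability at least $c/2$, the set $\{f\ge\lambda\}$ has an unbounded component meeting $Q$. Define $I_-$ in the same way using $\{f\le\lambda\}$. Then $I_+\cup I_-=\R$, and neither set is all of $\R$ because $f$ is bounded on $Q$. The event in the definition of $I_+$ is decreasing in $\lambda$, and by Lemma~\ref{lem:limit} it holds at $\lambda$ whenever it holds at all smaller levels. Hence $I_+$ is closed, and similarly so is $I_-$. As $\R$ is connected, there is some $\lambda\in I_+\cap I_-$. If $f$ and $-f$ have the same law, then $0$ lies in both sets, since it lies in one of them. By ergodicity, $\{f\ge\lambda\}$ and $\{f\le\lambda\}$ almost surely both have an unbounded component, and Lemma~\ref{lem:interface} completes the proof.

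For (ii), take for each $j$ a $(k+1)$-colouring of $\R^k$ whose monochromatic components have diameter at most $1/j$, and apply Theorem~\ref{thm:main} to its preimage. With probability at least $c$ there is a continuum $K_j$ of diameter at least $j$ which meets $Q$ and for which $f(K_j)$ has diameter at most $1/j$. With probability at least $c$ this happens for infinitely many $j$. Lemma~\ref{lem:limit} and the continuity of $f$ then give an unbounded connected set on which $f$ is constant, and we conclude by ergodicity.
\end{proof}

\section{Finitely dependent colourings}\label{sec:findep}

We now prove Theorem~\ref{thm:findep}. There is no Efron--Stein decomposition in this setting, so we use surfaces which are far apart away from the origin.

\begin{proof}[Proof of Theorem~\ref{thm:findep}]
By restricting to a coordinate subspace we may assume that $d=4$. Let $k$ be the range of dependence; constants in this proof depend only on $k$. Identify $\R^2$ with $\mathbb{C}$, take $n=2$, and let $\psi(x)=ax+b$, where $a$ and $b$ are independent and uniform on the unit square. As before, we write $\bE$ for expectation over $a$ and $b$, and $\bE_a$ for expectation over $b$ alone.

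Since $b$ is uniform modulo $\Z^2$, the law of $|\cC_w|$ given $a$, averaged over $b$ and the colouring, does not depend on $w$. By Lemma~\ref{lem:hex}, under this law $|\cC_w|\ge t$ with probability at least $1/t$. Thus, for $N\ge3$,
\[
 \mu(a):=\bE_a\E Y_w\ge\sum_{t=1}^N\frac1t\ge\log N.
\]
Let $M=\bE[Y_0/\mu(a)]$, so that $\E M=1$.

\begin{claim}
We have $\E M^2\le C$.
\end{claim}
\begin{proof}
Let $\psi'(x)=a'x+b'$ be an independent copy of $\psi$, and define $Y'$ using $\psi'$. Both functions are 2-Lipschitz, and $|\psi(x)-\psi'(x)|\ge\frac12|a-a'||x|-1$. So there is a constant $C_0$ with the following property: if $\rho=\lceil C_0/|a-a'|\rceil$ and $D=B_\rho$, then the graph of $\psi'$ over $Q_{D^c}$ is at distance greater than $k+2$ from the graph of $\psi$. For fixed $\psi$ and $\psi'$, the variables $(Y')_w^{D^c}$ are therefore independent of $Y_0$, and Lemma~\ref{lem:exit} gives
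\[
 \E[Y_0Y'_0]\le\E Y_0\cdot\Big(\min\{|D|,N\}+\sum_{w\in\partial D}\E Y'_w\Big).
\]
The set $D$ depends only on $a$ and $a'$. Averaging over $b$ and $b'$, dividing by $\mu(a)\mu(a')$, and then averaging over $a$ and $a'$, we obtain
\[
 \E M^2\le\frac{\bE\min\{|D|,N\}}{\log N}+\bE|\partial D|.
\]
Now $|D|\le C\rho^2$, $|\partial D|\le C\rho$ and $\bP(\rho>t)\le Ct^{-2}$, so both terms are bounded.
\end{proof}

Let $G_K$ be the event defined in the proof of Theorem~\ref{thm:main}. If $G_K$ fails, then $M\le(2K+3)^2/\log N$. Hence
\[
 1\le\frac{(2K+3)^2}{\log N}+C\,\Prb(G_K)^{1/2},
\]
and letting $N\to\infty$ shows that $\Prb(G_K)\ge C^{-2}$ for all $K$. The theorem follows from Lemma~\ref{lem:limit} and ergodicity.
\end{proof}

\section{Open problems}\label{sec:open}

Theorem~\ref{thm:main} determines exactly the dimensions in which every short-range 2-colouring percolates. For finitely dependent 2-colourings the case $d=3$ remains, and we expect the same answer.

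\begin{conjecture}
Every stationary finitely dependent $2$-colouring of\/ $\R^3$ percolates.
\end{conjecture}

The proof in Section~\ref{sec:findep} breaks down here because two planes through the origin share a line. The proof in Section~\ref{sec:short} deals with such intersections, but only by using the underlying product space.

We have seen that short-range colourings of $\R^d$ always percolate with $d-1$ colours, and need not do so with $d+1$. With exactly $d$ colours there is a counterexample in the plane, and we do not know what happens in higher dimensions.

\begin{problem}
For $d\ge3$, is there a short-range $d$-colouring of\/ $\R^d$ which does not percolate?
\end{problem}

Our proof uses only finitely many moments of the coding radius, although we have made no attempt to keep their number small. On the other hand, the colourings built from toasts show that finiteness of the coding radius is not enough.

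\begin{problem}
For which $\alpha>0$ does every $2$-colouring of\/ $\R^3$ that is a factor with $\E R^\alpha<\infty$ percolate?
\end{problem}

Finally, it would be interesting to know whether the method can be extended to factors which have no finite coding radius, such as Gaussian fields with slowly decaying kernels, and under what conditions the single level in Theorem~\ref{thm:level}(i) can be replaced by an interval.

\end{document}
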